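\documentclass[10pt]{amsart}
\usepackage{amssymb}

\title[The Moduli Space of Curves of Genus 17]
{The Moduli Space of Curves of Genus 17 Is Not of General Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{notation}{Notation}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
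\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\mb}{\overline{\mathcal{M}}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\tL}{\widetilde{L}}

\begin{document}

\begin{abstract}
We prove that every effective divisor on the moduli space of stable
curves of genus $17$ has slope at least $13/2$. In particular $\Mb_{17}$
is not of general type. The proof uses the liaison between space curves
of degree $14$ and genus $17$ and space curves of degree $11$ and genus
$8$. Its main step is to show that the quintics containing the latter
curves, and their linear syzygies, form semistable sheaves on the
Jacobian of a very general curve of genus $8$.
\end{abstract}

\maketitle

\section{Introduction}

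Whether the moduli space $\Mb_g$ of stable curves is of general type
depends on the position of its canonical class
\[
K_{\Mb_g}=13\lambda-2\delta-\delta_1,\qquad
\delta=\delta_0+\dots+\delta_{\lfloor g/2\rfloor},
\]
relative to the effective cone. The basic invariant is the \emph{slope}
\[
s_g=\inf\{a/b \mid b>0,\ a\lambda-b\delta\text{ is effective}\}.
\]
If $\Mb_g$ is of general type, then $s_g<13/2$.

Harris, Mumford and Eisenbud \cite{HM,EH} showed that $\Mb_g$ is of
general type for $g\ge24$, and Farkas, Jensen and Payne \cite{FJP} added
$g=22,23$. In a recent preprint Farkas \cite{F} proves the same for
$g=19,20$ and gives a virtual computation for $g=21$. In the other
direction, $\Mb_g$ is unirational for $g\le14$ (see \cite{V}) and
rationally connected for $g=15$ \cite{BV}. The lower bound of Chang and
Ran \cite{CR} for $s_{16}$ was corrected by Tseng \cite{T} to a value
below $13/2$. Farkas and Verra then showed that $\Mb_{16}$ is not of
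general type \cite{FV1}, and recently that it is uniruled \cite{FV2}.
These results leave open whether $\Mb_{17}$ and $\Mb_{18}$ are of general
type. We answer the first question.

\begin{thm}\label{thm:slope}
Let $a\lambda-\sum_{i=0}^8 b_i\delta_i$ be an effective class on
$\Mb_{17}$, with $b_i\ge b\ge 0$ for all $i$. Then $a\ge\frac{13}{2}b$.
In particular $s_{17}\ge 13/2$.
\end{thm}

\begin{cor}\label{cor:main}
The moduli space $\Mb_{17}$ is not of general type.
\end{cor}

Together with \cite{F}, this shows that the least genus for which $\Mb_g$
is of general type is $18$ or $19$. We do not determine the exact Kodaira
dimension of $\Mb_{17}$.

The arguments in genus $15$ and $16$ use curves that sweep out the moduli
space or a divisor in it. We use instead a subvariety of codimension $7$
together with its normal bundle. Let $B$ be a general curve of genus $8$
and $L$ a general line bundle of degree $11$ on it. Then $L$ embeds $B$
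in $\PP^3$, where it lies on eight independent quintics. A pencil of these
links $B$ to a curve of degree $14$ and genus $17$. Thus a bundle of
Grassmannians $G(2,8)$ over the Jacobian $J=\Pic^{11}(B)$ maps rationally
to $\Mb_{17}$.

The quintics form a sheaf of slope $-3\theta$ on $J$, and their linear
syzygies form a sheaf of slope $-5\theta$. For these two values, both the
conormal bundle of our subvariety and the canonical class of $\Mb_{17}$
have degree zero in the direction of $J$, while $\lambda$ has positive
degree. If the two sheaves are semistable, a section of
$a\lambda-b\delta$ with $a<\frac{13}{2}b$ must therefore vanish to
infinite order along the Grassmann bundle. Their semistability is our
main technical result, Theorem \ref{thm:main}. To prove it we observe
that a destabilizing subsheaf would be defined over the universal
Jacobian, which forces it to destabilize by at least $7\theta$. A
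degeneration shows that so large an excess is impossible.

Several of the ingredients are known. Liaison \cite{PS} with curves of
genus $8$ is the basis of Verra's parametrization of $\Mb_{14}$ \cite{V}.
Chern classes of the multiplication maps $\Sym^n\cV\to\pi_*\cL^n$ over
spaces of linear series have been used to bound slopes from above, for
instance in \cite{Kh}. The leading-term argument is the one that shows
that curves with nef normal bundle meet effective divisors non-negatively
\cite{DPS,O}. The divisibility by $7$ is the Franchetta property of the
universal Jacobian \cite{Ko,MV}, and the computation on the degenerate
curve follows Hirschowitz's Horace method \cite{H}.

In Section \ref{sec:locus} we deduce Theorem \ref{thm:slope} from Theorem
\ref{thm:main}. Section \ref{sec:moduli} defines the sheaves on the
Jacobian and states that theorem. In Section \ref{sec:special} we state
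two lemmas on special families of curves and derive the theorem from
them. The lemmas of Sections \ref{sec:moduli} and \ref{sec:special} are
proved in Section \ref{sec:proofs}, apart from some general position
statements that are checked in the appendix.

\begin{notation}
We work over $\C$. We write $\PP(\cV)=\operatorname{Proj}\Sym\cV$.
Semistability means slope semistability; on a Jacobian it is taken with
respect to the theta class $\theta$, and Chern classes there are
numerical. We use freely that tensor products and Schur powers of
semistable bundles on a smooth projective curve are semistable.
\end{notation}

\section{A Brill--Noether Locus in Genus 17}\label{sec:locus}

We work over an open subset $P^\circ$ of the $29$-dimensional space of
pairs $(B,L)$, where $B$ is a smooth curve of genus $8$ and $L$ is a
nonspecial line bundle of degree $11$. The precise definitions are in
Section \ref{sec:moduli}. On $P^\circ$ there is a bundle $\cV$ with
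fibres $V=H^0(L)$ and a flat family $\cB\subset\PP(\cV)$. Its fibre $B_L$
is the curve $B$ embedded by $L$, except over a divisor $\Delta$, where
the image of $B$ has one node and $B_L$ has an embedded point at the
node. Each $B_L$ is cut out by quintics. The bundles $\cI_n$ with fibres
$H^0(I_{B_L}(n))$, $n=5,6$, fit into an exact sequence
\begin{equation}\label{eq:syz}
0\to\cS\to\cV\otimes\cI_5\to\cI_6\to0,
\end{equation}
where $\cI_5$, $\cI_6$, $\cS$ have ranks $8$, $25$, $7$.

Let $Z=G(2,\cI_5)\to P^\circ$ be the Grassmann bundle of pencils of
quintics. It is smooth of dimension $41$. Let $\cU$ be the tautological
subbundle and put $\cO_Z(1)=\det\cU^\vee$. Let
$\cX\subset\PP(\cV)_Z$ be the family of base loci $X$ of the pencils $U$.

Where $X$ is a curve we can form the residual scheme of $\cB$ in $\cX$.
Away from the nodes, write locally $I_\cB=(a_1,a_2)$ and write a basis of
$\cU$ as $F=Ma$, with $M$ a $2\times2$ matrix. The residual scheme has
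ideal $(F_1,F_2,\det M)$ and is flat with Cohen--Macaulay fibres
\cite{PS}.

Near a node, Lemma \ref{lem:node} gives $I_\cB=(a_1,a_2)(b_1,b_2)$, so
$\cU$ is given by a pencil of $2\times2$ matrices of functions. If $U$ is
general, this pencil is general at the node and can be diagonalized
nearby. After a change of the generators $a_i$ and $b_i$ we then have
\begin{equation}\label{eq:standard}
I_\cX=(a_1b_1,\ a_2b_2),
\end{equation}
where any three of $a_1,a_2,b_1,b_2$ are local coordinates on the fibre
$\PP^3$. The residual scheme consists of the two branches $a_1=b_2=0$ and
$a_2=b_1=0$, each smooth over $Z$. We separate these two branches.

The result is a flat family of curves $\cC$ with an unramified map
$f\colon\cC\to\PP(\cV)_Z$. We write $C$ for a fibre.

\begin{defn}
Let $\fM$ be the stack of connected reduced curves of arithmetic genus
$17$ with planar singularities, ample dualizing sheaf and no nonzero
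vector fields. Let $Z^\circ\subset Z$ be the open set where $X$ is a
reduced curve, \eqref{eq:standard} holds at the node if there is one, and
$C$ belongs to $\fM$. Let $\mu\colon Z^\circ\to\fM$ be the moduli map.
\end{defn}

The stack $\fM$ is a smooth Deligne--Mumford stack of dimension $48$, not
separated, whose cotangent bundle has fibres
$H^0(\Omega_C\otimes\omega_C)$. It contains $\mb_{17}$ as an open
substack. The complement has codimension at least $2$, because the
general singular fibre in the versal deformation of a plane curve
singularity has a single node. On $\mb_{17}$ we have
$K_\fM=13\lambda-2\delta$ \cite{HM}.

\begin{lemma}\label{lem:codim}
Let $(B,L)\in P^\circ$. The set $Z^\circ$ meets the fibre $G(2,8)$ over
$(B,L)$. If $(B,L)\notin\Delta$, its complement in that fibre has
codimension at least $2$.
\end{lemma}

\begin{proof}
Suppose first that $(B,L)\notin\Delta$. It suffices to show that a
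general line in $G(2,8)$ lies in $Z^\circ$. Such a line is a general
pencil in $|C|=|5H-B|\cong\PP^6$ on a general quintic $S\supset B$, where
$H$ is the plane class. Since $B$ is cut out by quintics, $S$ is smooth
and $|C|$ has no base points. We have $K_S=H$ and
\[
B^2=3,\qquad C\cdot H=14,\qquad C\cdot B=52,\qquad C^2=18,
\]
so $C$ has degree $14$ and arithmetic genus $17$.

We claim that $|C|$ contracts no curve. Otherwise the generically finite
map $\operatorname{Bl}_B\PP^3\to\PP^7$ given by the quintics would
contract an irreducible surface to a curve. That surface cuts on the
general $S$ a reduced divisor $R\sim tH-mB$ with $t\ge0$ and
$R\cdot C=0$. Hence $(t,m)=j(26,7)$ with $j\ge1$. A component $G$ of $R$
of degree $e$ has $G\cdot B=5e$, so $G\cdot R=-9je$. But
$G\cdot R\ge G^2\ge-2-e$ by adjunction, a contradiction.

Thus $C$ is ample, and all members of $|C|$ are connected with ample
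dualizing sheaf. The members that contain a given curve form a subspace
of codimension at least $2$. Let $W\subset|C|$ be any irreducible
divisor. It follows that a general member of $W$ does not contain $B$ and
that each of its components moves on $S$. Since $S$ is of general type,
these components have geometric genus at least $2$. If one of them were
multiple, a $4$-dimensional family of members of $W$ would be singular at
a general point of $S$. This is impossible, since the members of $|C|$
singular at that point form a $\PP^3$. So a general member of $W$ gives a
point of $Z^\circ$, which proves the second assertion.

Now let $(B,L)\in\Delta$ and let $U$ be general. Then
\eqref{eq:standard} holds at the node, and the residual curve is smooth
elsewhere by Bertini's theorem. So $C$ is smooth. It is connected of
genus $17$ because it is a flat limit of such curves.
\end{proof}

\begin{prop}\label{prop:conormal}
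Put $\cN=\cS\otimes\det\cV\otimes\cO_Z(1)$. On $Z^\circ$ the following
hold.
\begin{enumerate}
\item The Hodge bundle of $\cC$ is
$\bigl(\cI_6/(\cV\otimes\cU)\bigr)\otimes\det\cV\otimes\cO_Z(1)$.
\item There is an exact sequence of vector bundles
$0\to\cN\to\mu^*\Omega_\fM\to\cQ\to0$ and a map $\cQ\to\Omega_Z$ that is
generically an isomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
By adjunction $\omega_{\cX/Z}=\cO_\cX(6)\otimes\det\cV\otimes\cO_Z(1)$.
Duality for the finite map $\cC\to\cX$ gives
\[
f_*\omega_{\cC/Z}=(I_\cB/I_\cX)\otimes\omega_{\cX/Z}.
\]
The separation of the two branches does not affect this formula, since it
takes place in codimension $2$ on $\cX$. All these sheaves are flat over
$Z^\circ$, and $H^1(I_X(n))=0$ for all $n$. This proves (1). It also
shows that the direct image of $\omega_{\cC/Z}(-1)$ is
$(\cI_5/\cU)\otimes\det\cV\otimes\cO_Z(1)$, of rank $6$. By Riemann--Roch,
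$H^0(\cO_C(1))=V$. By \eqref{eq:syz}, the Petri map
\[
V\otimes H^0(\omega_C(-1))\to H^0(\omega_C)
\]
is surjective, and its kernels $H^0(f^*\Omega_{\PP^3}\otimes\omega_C)$
form the bundle $\cN$.

The differential of $f$ gives a map $\cN\to\mu^*\Omega_\fM$. Its kernel
on a fibre is $H^0(N_C^\vee\otimes\omega_C)=H^0(N_C(-4))$, where $N_C$ is
the normal bundle of $f\colon C\to\PP^3$. We show that this group
vanishes.

A basis $F=(F_1,F_2)$ of $U$ gives injections
$dF\colon N_C\to\cO_C(5)^2$ and $dF\colon N_B\to\cO_B(5)^2$. A section of
$N_C(-4)$ is therefore determined by a pair of linear forms
$\ell\in V^2$. We claim that $\ell|_B$ lies in the image of $N_B(-4)$.
This is a local question. Away from the node, the section is a
homomorphism $\psi\colon I_C\to\cO_C$ with $\psi(F)=\ell$. Apply $\psi$
to the identity $M^{\mathrm{adj}}F=(\det M)a$. We find that the entries
of $M^{\mathrm{adj}}\ell$ lie in $I_B+I_C=(a_1,a_2,\det M)$. So on $B$ we
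have $M^{\mathrm{adj}}\ell=(\det M)v$ for a regular vector $v$, and hence
$\ell=Mv$, as claimed. At the node, \eqref{eq:standard} shows that on
each of the four branches of $X$ the image of $dF$ consists exactly of
the pairs that vanish at the node. The claim follows there too.

Now $H^0(N_B(-4))=H^1(N_B)^\vee=0$, because $L$ is nonspecial. So
$\ell=0$, and $\cN$ is a subbundle of $\mu^*\Omega_\fM$.

The dual map $T_\fM\to H^1(f^*T_{\PP^3})$ sends a first-order deformation
of $C$ to the obstruction to extending $f$. It therefore vanishes on the
image of $T_Z$. This gives the map $\cQ\to\Omega_Z$ between bundles of
rank $41$. It is generically an isomorphism if $\mu$ is generically
finite. At a general point $C$ is smooth, and $\cO_C(1)$ is isolated in
$W^3_{14}(C)$ because the Petri map is surjective. Moreover
$H^0(I_C(5))/U=H^0(\omega_B(-1))=0$, so $(C,\cO_C(1))$ determines $U$ and
$(B,L)$. Thus $\mu$ is generically finite.
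\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slope}]
After adding boundary divisors and passing to a multiple, we have a
nonzero section $\sigma$ on $\mb_{17}$ of the line bundle
\[
\mathcal{D}=2a\lambda-2b\delta=(2a-13b)\lambda+bK_\fM ,
\]
with $a$ and $b$ integers. It extends to $\fM$.

Let $B$ be very general, and let $T\subset J=\Pic^{11}(B)$ be a general
complete intersection curve of large multiples of $\theta$. By Theorem
\ref{thm:main}, $T$ lies in $P^\circ$. By the same theorem and the
restriction theorem of Mehta and Ramanathan \cite{MR}, the bundles
$\cI_5|_T$ and $\cS|_T$ are semistable. Their classes, and those of $\cV$
and $\cI_6$, are
\[
c_1(\cV)=-\theta,\qquad c_1(\cI_5)=-24\theta,\qquad
c_1(\cI_6)=-69\theta,\qquad c_1(\cS)=-35\theta.
\]
Let $q\colon Y\to T$ be the restriction of $Z$ and put
$Y^\circ=Y\cap Z^\circ$. By Lemma \ref{lem:codim}, $Y\setminus Y^\circ$
has codimension at least $2$. Since $B$ and $T$ are general,
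$\cQ|_{Y^\circ}\to\Omega_Z|_{Y^\circ}$ is injective.

Put $\eta=c_1(\cO_Y(1))$ and $\xi=\eta-6\theta$. Say that a vector bundle
on $Y$ has \emph{level} $c$ if it is of the form
$q^*\cA\otimes\cO_Y(j)$ with $\cA$ semistable, and
$c_1/\rk=j\xi+c\theta$. Levels add under tensor products, and $\Sym^i$
multiplies the level by $i$.

A bundle of negative level has no nonzero section. Indeed,
$q_*\cO_Y(j)$ vanishes for $j<0$. For $j\ge0$ it is the Schur power
$\mathbf{S}_{(j,j)}\cI_5^\vee$, which is semistable of slope
$6j\,\theta\cdot T$. So the direct image of a bundle of level $c$ is zero
or semistable of slope $c\,\theta\cdot T$.

We need four levels. The last is computed from Proposition
\ref{prop:conormal}(1), which also extends $\mu^*\lambda$ to $Y$.
\[
\begin{array}{c|c|c}
\text{bundle}&c_1/\rk&\text{level}\\ \hline
\cN&-5\theta-\theta+\eta=\xi&0\\
q^*\End\cI_5&0&0\\
K_{Y/T}&-8\eta+48\theta=-8\xi&0\\
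\mu^*\lambda&(-69\theta+2\theta+4\eta)+17(\eta-\theta)=21\xi+42\theta&42
\end{array}
\]

Let $\nu$ be the least multiplicity of $\sigma$ at the points of
$\mu(Y^\circ)$. The $\nu$-jet of $\sigma$ pulls back to a nonzero section
of $\Sym^\nu(\mu^*\Omega_\fM)\otimes\mu^*\mathcal{D}$ on $Y^\circ$.

The bundle $\Omega_{P^\circ}|_T$ is an extension of trivial bundles,
namely the cotangent bundles of $J$ and of the base $\mathcal{M}_8$. The
bundle $\Omega_{Y/T}=\cU\otimes(\cI_5/\cU)^\vee$ is a subbundle of
$q^*\End\cI_5$. So on $Y^\circ$ the bundle $\mu^*\Omega_\fM$ is an
extension of $\cQ$ by $\cN$, and $\cQ$ injects into a bundle that is
filtered by subbundles of bundles of level $0$. Taking symmetric powers,
we see that $\Sym^\nu(\mu^*\Omega_\fM)$ has a filtration whose graded
pieces inject into bundles of level $0$. Taking determinants, we see that
$\mu^*K_\fM$ injects into $\det\cN\otimes K_{Y/T}$, which has level $0$.

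Since $b\ge0$, we obtain a nonzero section over $Y^\circ$ of a bundle of
level $42(2a-13b)$. It extends to $Y$. Hence $2a-13b\ge0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
If a resolution of $\Mb_{17}$ had big canonical class, its push-forward
$13\lambda-2\delta-\delta_1$ would be big. A multiple of
$(13-\epsilon)\lambda-2\delta-\delta_1$ would then be effective for some
rational $\epsilon>0$, contradicting Theorem \ref{thm:slope}.
\end{proof}

\section{Moduli of Space Curves of Genus 8}\label{sec:moduli}

Let $\cP$ be the stack of pairs $(B,L)$, with $B$ a smooth curve of genus
$8$ and $L$ a line bundle of degree $11$ with $h^1(L)=0$. We keep the
scalar automorphisms of $L$. Let $\cL$ be the universal line bundle on
the universal curve $\pi$, and put
\[
\cV=\pi_*\cL,\qquad
\cI_n=\ker\bigl(\Sym^n\cV\to\pi_*\cL^{n}\bigr),\qquad
\cS=\ker\bigl(\cV\otimes\cI_5\to\cI_6\bigr).
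\]

To work with varieties, choose an irreducible variety, \'etale over
$\mathcal{M}_8$, over which the universal curve has a section. Let $P$ be
its relative $\Pic^{11}$, with the Poincar\'e bundle normalized along the
section. We use the same letters for the corresponding sheaves on the
nonspecial locus of $P$ and of its general fibre $J=\Pic^{11}(B)$. The
special line bundles have codimension $5$ in $J$, so they do not affect
first Chern classes or semistability. By Grothendieck--Riemann--Roch
\cite[Chapter VIII]{ACGH},
\begin{equation}\label{eq:grr}
c_1(\pi_*\cL^n)=-n^2\theta\quad\text{on }J\qquad(n\ge1).
\end{equation}

\begin{lemma}\label{lem:node}
Let $B$ be general. The nonspecial $L\in J$ that are not very ample form
an irreducible divisor $\Delta$ of class $21\theta$. For general
$L\in\Delta$, the map $B\to\PP^3$ is an immersion that identifies one pair
of points, with distinct tangent lines. The two corresponding branches of
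the image of $B\times J$ in $\PP(\cV)$ meet transversally.
\end{lemma}

Let $P'\subset P$ be the open set where $L$ is nonspecial and is either
very ample or has the properties of the general point of $\Delta$ listed
in the lemma. We also write $\Delta$ for the divisor in $P'$ where $L$ is
not very ample. Let $\cB$ be the image of the universal curve in
$p\colon\PP(\cV)\to P'$.

At a node there are local fibre coordinates $u,v,z$ and a local equation
$t$ of $\Delta$ such that
\[
I_\cB=(v,z)\cap(u,z-t)=(v,z)(u,z-t).
\]
So $\cB$ is flat over $P'$, and its fibre $B_L$ over a point of $\Delta$
has local ideal $(uv,uz,vz,z^2)$. For $n\ge2$ the sheaf $p_*\cO_\cB(n)$
is the kernel of a surjection from $\pi_*\cL^n$ to a line bundle on
$\Delta$, and $R^1p_*\cO_\cB(n)=0$. Thus $p_*\cO_\cB(n)$ is locally free
of rank $11n-7$ and commutes with base change, and on $J$
\begin{equation}\label{eq:image}
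c_1\bigl(p_*\cO_\cB(n)\bigr)=-(n^2+21)\theta .
\end{equation}

Where $\Sym^5\cV\to p_*\cO_\cB(5)$ is surjective we have
$H^1(I_{B_L}(5))=0$, so $I_{B_L}$ is $6$-regular. There $\cI_5$ and
$\cI_6$ are vector bundles of ranks $8$ and $25$, with fibres
$H^0(I_{B_L}(5))$ and $H^0(I_{B_L}(6))$.

\begin{defn}
Let $P^\circ\subset P'$ be the open set where both
$\Sym^5\cV\to p_*\cO_\cB(5)$ and $\cV\otimes\cI_5\to\cI_6$ are
surjective.
\end{defn}

On $P^\circ$ the sequence \eqref{eq:syz} is exact, and by regularity each
$B_L$ is cut out by quintics.

\begin{thm}\label{thm:main}
Let $B$ be a very general curve of genus $8$ and $J=\Pic^{11}(B)$.
\begin{enumerate}
\item The complement of $J\cap P^\circ$ in $J$ has codimension at least
$2$.
\item On $J$ we have $c_1(\cI_5)=-24\theta$, $c_1(\cI_6)=-69\theta$ and
$c_1(\cS)=-35\theta$.
\item The sheaves $\cI_5$ and $\cS$ on $J$ are semistable.
\end{enumerate}
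\end{thm}

\section{Special Families of Space Curves}\label{sec:special}

We bound the degrees of subsheaves of $\cI_5$ and $\cS$ by letting $B$
acquire a node and restricting to a rational curve in its compactified
Jacobian. Section \ref{sec:def} defines these rational curves, Section
\ref{sec:comp} states the computation on them, and Section \ref{sec:det}
compares degrees on them with degrees on $J$.

\subsection{Definitions of Families}\label{sec:def}

Let $\tB\subset\PP^4$ be a nodal curve of genus $7$, embedded by the
complete linear system of a nonspecial line bundle $\tL$ of degree $11$.
Let $\Lambda$ be the line through two smooth points $p',p''$. Gluing $p'$
to $p''$ gives a curve of genus $8$. For $\tau\in\Lambda$, let $L_\tau$
be the sheaf on this curve given by the kernel of
\[
\tL\to\tL_{p'}\oplus\tL_{p''}=H^0(\cO_\Lambda(1))\to\cO_\Lambda(1)_\tau .
\]
The $L_\tau$ form a flat family of nonspecial torsion-free sheaves of
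rank one and degree $11$. They are invertible for $\tau\ne p',p''$, and
the sections of $L_\tau$ define the projection from $\tau$. We call this
family a \emph{line of projections}. On it
$\cV=\cO_\Lambda^3\oplus\cO_\Lambda(-1)$.

Choose coordinates $(x_0,x_1,x_2,y,z)$ on $\PP^4$ with
$\Lambda=\{x=0\}$ and $y(p'')=z(p')=0$. The projection from
$\tau=(s:t)$ is given by $(x_0,x_1,x_2,w)$, where $w=sy+tz$. Give the
variables the bidegrees
\[
\deg x_i=(1,0),\qquad \deg w=(1,1),\qquad \deg s=\deg t=(0,1).
\]
Then $H^0(\Lambda,\Sym^m\cV(n))$ is the space $R_{m,n}$ of polynomials in
$x,w,s,t$ of bidegree $(m,n)$. Let $\Sigma\subset\PP(\cV)$ be the surface
swept out by the projections of $\tB$.

\begin{defn}
Let $I(n)\subset R_{5,n}$ be the space of polynomials that vanish on
$\Sigma$. Let $S(n)$ be the space of relative $1$-forms
\[
\alpha=Q_0\,dx_0+Q_1\,dx_1+Q_2\,dx_2+Q_3\,dw,\qquad
x_0Q_0+x_1Q_1+x_2Q_2+wQ_3=0,
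\]
with $Q_0,Q_1,Q_2\in I(n)$ and $Q_3\in I(n-1)$.
\end{defn}

Thus $S(n)$ is the space of sections of $\cV\otimes\Sym^5\cV(n)$ whose
value at a general $\tau$ is a linear syzygy among quintics containing
the projected curve.

\begin{defn}\label{def:special}
The \emph{special line of projections} is defined as follows. Let
$E\subset\PP^4$ be an elliptic normal quintic and let $p',p''\in E$ be
general points. For $j=1,2,3$ let $A_j$ be a general divisor of degree
$3$ on $E$, let $\Pi_j$ be the plane that it spans, and let
$\Gamma_j\subset\Pi_j$ be a general conic through $A_j$. Put
\[
\tB=E\cup\Gamma_1\cup\Gamma_2\cup\Gamma_3 .
\]
\end{defn}

This curve has degree $11$ and genus $7$. It is nonspecial because
$\cO_{\Gamma_j}(1)(-A_j)$ has degree $-1$.

\subsection{Computations on the Special Family}\label{sec:comp}

\begin{lemma}\label{lem:special}
For the special line of projections the following hold.
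\begin{enumerate}
\item For general $\tau$, the projected curve lies on at most $8$
independent quintics, and these have at most $7$ independent linear
syzygies.
\item $\dim I(2)\le1$.
\item $\dim S(4)\le4$.
\end{enumerate}
\end{lemma}

A nodal curve with a nonspecial line bundle can be smoothed together with
the bundle and all its sections. By semicontinuity, (2) and (3) therefore
hold for a general line of projections with $\tB$ smooth. In the same way
(1) holds for a general $(B,L)\in P$. Since $56-48=8$ and
$4\cdot8-25=7$, this says that $P^\circ$ is not empty.

\subsection{Determinants of Subsheaves}\label{sec:det}

Call a subsheaf $\cF$ of $\cI_5$ or $\cS$ \emph{universal} if it is a
saturated subsheaf on the stack $\cP$.

\begin{lemma}\label{lem:det}
Let $\cF$ be a universal subsheaf of rank $r$. On a general $J$ we have
$c_1(\cF)=-d\theta$ for an integer $d$.
\begin{enumerate}
\item If $\cF\subset\cI_5$, then $d\equiv3r\pmod 7$ and
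$3r-d\le\dim I(2)$.
\item If $\cF\subset\cS$, then $d\equiv5r\pmod 7$ and
$5r-d\le\dim S(4)$.
\end{enumerate}
Here $I(2)$ and $S(4)$ refer to a general line of projections.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem:special} and \ref{lem:det}, the numbers $3r-d$ and
$5r-d$ are multiples of $7$ that are at most $1$ and $4$ respectively.
So every universal subsheaf satisfies
\begin{equation}\label{eq:bound}
d\ge3r\quad\text{if }\cF\subset\cI_5,\qquad\qquad
d\ge5r\quad\text{if }\cF\subset\cS .
\end{equation}

We have $c_1(\Sym^5\cV)=-70\theta$ and $c_1(\Sym^6\cV)=-126\theta$. The
cokernel of $\Sym^5\cV\to p_*\cO_\cB(5)$ on $J$ is a torsion sheaf. If
$D$ is its divisor, then \eqref{eq:image} gives
\[
c_1(\cI_5)=-70\theta+46\theta+[D].
\]
Applying \eqref{eq:bound} to $\cF=\cI_5$, we find $D=0$. So
$c_1(\cI_5)=-24\theta$, and $I_{B_L}$ is $6$-regular outside codimension
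$2$. It follows that $c_1(\cI_6)=-126\theta+57\theta=-69\theta$.

Likewise, if $D'$ is the divisor of the torsion cokernel of
$\cV\otimes\cI_5\to\cI_6$, then
\[
c_1(\cS)=-8\theta-96\theta+69\theta+[D']=-35\theta+[D'].
\]
Applying \eqref{eq:bound} to $\cF=\cS$, we find $D'=0$. Together with
Lemma \ref{lem:node} this proves (1) and (2).

Consider the maximal destabilizing subsheaf of $\cI_5$ or $\cS$ on the
Jacobian of the geometric generic curve. It is unique, and it is
compatible with a change of normalization of the Poincar\'e bundle. It
therefore descends to a dense open substack of $\cP$, and its saturation
is universal. By \eqref{eq:bound} its slope does not exceed that of the
whole sheaf. This proves (3) for the geometric generic curve, and hence
for a very general one.
\end{proof}

\section{Proofs of Lemmas}\label{sec:proofs}

\begin{proof}[Proof of Lemma \ref{lem:node}]
A nonspecial $L$ fails to embed the divisor $x+y$ exactly when
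$L=K_B(x+y-D)$ with $D$ effective of degree $5$. So the closure of
$\Delta$ is the image of the product of symmetric powers
$B_2\times B_5$.

Let $(x+y,D)$ be general. Then $L$ is nonspecial and $h^0(D)=1$. Suppose
that $L$ also fails to embed $x'+y'\neq x+y$. Then
$D+x'+y'\sim D'+x+y$ for some effective $D'$, and these two divisors are
distinct because $x,y\notin D$. So $D$ and $x+y$ are contained in members
of one $\mathfrak g^1_7$. The variety $G^1_7(B)$ has dimension $4$, so
such pairs $(x+y,D)$ depend on at most $6$ parameters. This contradicts
generality.

Thus $L$ defines an immersion that identifies only $x$ and $y$, and
$B_2\times B_5$ maps birationally to its image. By Poincar\'e's formula
the class of the image is $\binom72\theta=21\theta$. The two tangent
lines are distinct because $h^0(L(-2x-2y))=h^0(K_B(-D-x-y))=1$.

Finally, $H^1(T_{\PP^3}|_B(-x-y))$ is dual to the kernel of
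$V\otimes H^0(D)\to H^0(K_B(x+y))$, which is zero. So first-order
deformations of the map $B\to\PP^3$ move the images of $x$ and $y$
independently. This is the asserted transversality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:det}]
Enlarge $\cP$ to the stack $\overline\cP$ of pairs $(B,L)$, where $B$ is
irreducible with at most one node and $L$ is torsion-free of rank one and
degree $11$, with $h^1(L)=0$. This stack is smooth: at a sheaf that is
not invertible, the map to $\mb_8$ has the local form $t=uv$ \cite{C}.
Its boundary is reduced and irreducible, and is pulled back from $\mb_8$.
The bundle $\cV$ extends to $\overline\cP$. Extend $\cF$ to a saturated
subsheaf of $\Sym^5\cV$ in case (1), and of $\cV\otimes\Sym^5\cV$ in case
(2).

By \cite[Theorem A]{MV}, the Picard group of the stack of line bundles of
given degree on smooth curves of genus $g\ge3$ is generated by the
determinants of cohomology of $\omega_\pi$, $\cL$ and
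$\omega_\pi\otimes\cL$. Put
\[
\cK=\det R\pi_*(\omega_\pi\otimes\cL)\otimes(\det\cV)^{-1}.
\]
Then, up to a line bundle pulled back from $\mb_8$,
\[
\det\cF\cong(\det\cV)^{d}\otimes\cK^{e}
\]
on $\overline\cP$, for some integers $d,e$.

When the curve $B$ is fixed, $\cK$ is the tensor product of the
restrictions of $\cL$ to the $14$ points of a general canonical divisor.
So $\cK$ is numerically trivial on $J$ and trivial on a line of
projections. Hence $\det\cF$ has class $-d\theta$ on $J$ and degree $-d$
on a line of projections.

The scalar automorphisms of $L$ act with weight $4$ on $\det\cV$ and with
weight $14$ on $\cK$. On $\det\cF$ they act with weight $5r$ in case (1)
and $6r$ in case (2). So $4d+14e$ equals $5r$ or $6r$. This gives the two
congruences.

At a general point of the boundary $\cF$ is a subbundle. By continuity,
its fibre there consists of quintics containing the nodal curve, or of
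linear syzygies among such quintics. A general line of projections passes
through a general point of the boundary. On it, $\cF$ therefore
determines a saturated subsheaf $\cF_0$ of $\Sym^5\cV$ or of
$\cV\otimes\Sym^5\cV$, of rank $r$, together with a nonzero map
$\det\cF|_\Lambda\to\det\cF_0$. Thus $\deg\cF_0\ge-d$, and
\[
h^0(\cF_0(n))\ge(n+1)r-d .
\]
In case (1) we have $H^0(\cF_0(2))\subset I(2)$, and in case (2) we have
$H^0(\cF_0(4))\subset S(4)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:special}]
Throughout, $\{j,k,l\}=\{1,2,3\}$. The plane $\Pi_j$ is disjoint from
$\Lambda$, so it has equations $y=y_j(x)$, $z=z_j(x)$. Its projections
sweep out the divisor
\[
P_j=\{u_j=0\}\cong\PP^2\times\Lambda,\qquad
u_j=w-sy_j(x)-tz_j(x)\in R_{1,1}.
\]
The conic $\Gamma_j$ sweeps out a divisor $q_j(x)=0$ in $P_j$. Put
$P_{kl}=P_k\cap P_l$ and $\rho=P_1\cap P_2\cap P_3$. By Proposition
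\ref{prop:general}(1), $P_{kl}$ is a family of lines over $\Lambda$ and
$\rho$ is a section. The direct images of $\cO(1)$ on them are
$\cV/\langle u_k,u_l\rangle$ and $\cV/\langle u_1,u_2,u_3\rangle$, which
have degrees $1$ and $2$.

We call the two points of $\Sigma\cap P_{kl}$ in Proposition
\ref{prop:general}(2) its \emph{marked points}. For general $\tau$, the
projection $E_\tau$ of $E$ meets the plane $u_j=0$ in $A_j$ and two
further points. Let $m_j$ be an equation, in that plane, of the line
through these two points. Note that $x$ embeds $E$ as a plane cubic.

\smallskip
\emph{Step 1: quintics in a general fibre.}
Let $Q$ be a quintic containing the projected curve. One condition makes
$Q$ vanish at the point $\rho(\tau)$. Its restriction to the line
$u_k=u_l=0$ is then a constant multiple of $q_kq_lu_j$, so three more
conditions make it vanish on the three lines. Its restriction to the
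plane $u_j=0$ is then a constant multiple of $q_ju_ku_lm_j$, so three
more conditions make it vanish on the three planes.

Now $Q/(u_1u_2u_3)$ is a quadric containing $E_\tau$. This curve is
integral and nondegenerate, of degree $5$ and arithmetic genus $2$, so it
lies on exactly one quadric $h$. There are therefore at most
$1+3+3+1=8$ independent quintics.

\smallskip
\emph{Step 2: syzygies in a general fibre.}
Regard a linear syzygy as a form $\alpha\in H^0(\Omega_{\PP^3}(6))$ whose
coefficients vanish on the projected curve. Its pull-back to the line
$u_k=u_l=0$ is a section of $\Omega_{\PP^1}(6)=\cO(4)$ divisible by
$q_kq_l$, so it is determined by one scalar. We claim:
\begin{equation}\label{eq:claim}
\begin{minipage}{0.8\textwidth}
the syzygies whose pull-backs to all three lines vanish form a space of
dimension at most $4$.
\end{minipage}
\end{equation}
This gives the bound $3+4=7$ in (1).

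Let $\alpha$ be such a syzygy. Its pull-back to the plane $u_j=0$ is
$q_j\beta$, with $\beta\in H^0(\Omega_{\PP^2}(4))$. By Proposition
\ref{prop:general}(4), $(v_1,v_2,v_3)=(u_k,u_l,m_j)$ are coordinates on
this plane, and $\beta$ vanishes at two points on each side of the
coordinate triangle, none of them a vertex. The pull-backs of $\beta$ to
the first two sides vanish. Its pull-back to the third side is a section
of $\cO(2)$ with two given zeros, so one condition makes it vanish too.
Then
\[
\beta=v_1v_2v_3\sum_i\ell_i\frac{dv_i}{v_i},\qquad
\ell_1+\ell_2+\ell_3=0,
\]
with $\ell_i$ linear. Each $\ell_i$ vanishes at two points of the side
$v_i=0$, so it is a multiple of $v_i$. Hence $\beta=0$.

So three conditions make the pull-backs of $\alpha$ to the three planes
vanish. Complete $u_1,u_2,u_3$ to a basis by $u_0$. Then
\[
\alpha=u_1u_2u_3\Bigl(g\,du_0+\sum_j c_j\frac{du_j}{u_j}\Bigr),\qquad
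gu_0+c_1+c_2+c_3=0,
\]
where $g\in\C h$ and $c_j$ is a cubic containing $E_\tau\cup\Gamma_j$.

These cubics form a space of dimension at least $20-14-4=2$. The
dimension is exactly $2$, because they restrict to multiples of $q_jm_j$
on $u_j=0$. A basis is $hu_j$, $c_j^0$, where $c_j^0$ is not divisible by
$h$. The cubics $c_1^0$ and $c_2^0$ are independent modulo $h$: the
fourth point in which $\Gamma_2$ meets the quadric is a general point of
it, and there $c_2^0$ vanishes while $c_1^0$ does not. So the map
$(g,c_1,c_2,c_3)\mapsto gu_0+c_1+c_2+c_3$ has a source of dimension $7$,
and its image contains $hV$, $c_1^0$ and $c_2^0$. Its kernel has
dimension at most $1$. This proves \eqref{eq:claim}.

\smallskip
\emph{Step 3: the space $I(2)$.}
Let $Q\in I(2)$. Its restriction to $\rho$ is a section of a line bundle
of degree $5\cdot2+2=12$. It vanishes at the twelve points of Proposition
\ref{prop:general}(3). So one condition makes $Q$ vanish on $\rho$, and
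we show that then $Q=0$.

On $P_{kl}$ we have $Q=q_kq_lu_j\cdot c(s,t)$ with $c$ linear. Since $Q$
vanishes at the two marked points, $c=0$. On $P_j$ we therefore have
$Q=q_ju_ku_l\cdot\ell(x)$, where $\ell$ is linear and independent of
$\tau$. It vanishes at the two further points of $E_\tau\cap\{u_j=0\}$.
As $\tau$ varies these cover the cubic $x(E)$, so $\ell=0$. Thus $Q$ is
divisible by $u_1u_2u_3\in R_{3,3}$. Since $Q$ has bidegree $(5,2)$, it
is zero. This proves (2).

\smallskip
\emph{Step 4: pull-backs to the lines.}
Let $\alpha\in S(n)$ with $n\le4$. Its pull-back to the family of lines
$P_{kl}$ is $q_kq_l$ times a section of
\[
\Omega_{P_{kl}/\Lambda}(2)\otimes\cO_\Lambda(n)
=\det\bigl(\cV/\langle u_k,u_l\rangle\bigr)\otimes\cO_\Lambda(n)
=\cO_\Lambda(n+1).
\]
This section vanishes at the two marked points and at the four points of
$\rho$ where $q_j=0$, because $q_kq_l$ does not vanish at any of them.
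These six points lie over distinct points of $\Lambda$. Since
$n+1\le5$, the pull-back of $\alpha$ to $P_{kl}$ is zero.

\smallskip
\emph{Step 5: $S(3)=0$.}
Let $\alpha\in S(3)$. The three lines through a point of $\rho$ have
independent directions, so by Step 4 all coefficients of $\alpha$ vanish
on $\rho$. The coefficients of $\alpha$ on $P_{kl}$ are thus divisible by
$q_kq_lu_j$. The quotient is a section of
$\Omega_{\PP(\cV)/\Lambda}(1)|_{P_{kl}}\otimes\cO_\Lambda(2)$. It
therefore has the form $c\,du_k+c'\,du_l$, with $c,c'$ linear in $s,t$.
It vanishes at the two marked points, so it is zero.

The coefficient $Q_3\in I(2)$ vanishes on $\rho$, so $Q_3=0$ by Step 3.
The coefficients $Q_0,Q_1,Q_2$ vanish on all the $P_{kl}$. By Step 1, on
the plane $u_j=0$ of a general fibre they are constant multiples of the
single form $q_ju_ku_lm_j$. The relation $\sum x_iQ_i=0$ forces the
constants to vanish. So $Q_i=u_1u_2u_3\,g_i(x)$, where $g_i$ is a conic
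containing the cubic $x(E)$. Hence $\alpha=0$.

\smallskip
\emph{Step 6: the space $S(4)$.}
An element of $S(4)$ that vanishes on a fibre is the product of a linear
form in $s,t$ and an element of $S(3)$. By Step 5, restriction to a
general fibre is therefore injective on $S(4)$. By Step 4 the image lies
in the space described in \eqref{eq:claim}. This proves (3).
\end{proof}

\section{Appendix}

We keep the notation of Definition \ref{def:special} and of the proof of
Lemma \ref{lem:special}.

\begin{prop}\label{prop:general}
The special line of projections has the following properties.
\begin{enumerate}
\item For every $\tau\in\Lambda$ the linear forms $u_1,u_2,u_3$ are
independent.
\item Each $\Sigma\cap P_{kl}$ contains two points, over distinct points
of $\Lambda$, at which $q_kq_lu_j\ne0$.
\item Each $q_j$ has four distinct zeros on $\rho$, and the twelve points
so obtained are distinct. The zeros of $q_j$ do not lie in the fibres of
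the two points of $P_{kl}$ in (2).
\item For general $\tau$ the projection of $\tB$ is the nodal curve
obtained by gluing $p'$ to $p''$. In the plane $u_j=0$, the lines $u_k$,
$u_l$, $m_j$ form a triangle. The curves $\Gamma_k$, $\Gamma_l$, $E_\tau$
meet its respective sides in two points each, and these six points are
neither vertices nor on $\Gamma_j$.
\end{enumerate}
\end{prop}

\begin{proof}
The parameter space is irreducible, so we may check the conditions one at
a time.

(1) Regard $u_j(\tau)$ as the equation of the hyperplane of $\PP^4$
spanned by $\tau$ and $\Pi_j$. No hyperplane contains the six points
$A_2+A_3$, so $u_2(\tau)$ and $u_3(\tau)$ are always independent. As
$\tau$ varies, their linear combinations give a $2$-dimensional family of
hyperplanes. Each hyperplane contains finitely many divisors of degree
$3$ on $E$. So a general $A_1$ lies in none of them.

(2) Let $\sigma_j$ be an equation of $A_j$ on $E$, and write
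$u_j|_E=\sigma_j(sa_j+tb_j)$. Then $a_j,b_j$ form a basis of
$H^0(\cO_E(1)(-A_j))$, with $a_j(p'')=b_j(p')=0$. The divisor of
$a_kb_l-a_lb_k$ is $p'+p''+e_1+e_2$ for two points $e_1,e_2$. For each
$e_i$ there is a $\tau_i$ such that $sa_k+tb_k$ and $sa_l+tb_l$ both
vanish at $e_i$. The projection of $e_i$ from $\tau_i$ is a point of
$\Sigma\cap P_{kl}$. We show that these two points have the required
properties.

Move $A_k$ in its linear equivalence class. We have $\sigma_ka_k=y$ at
$p'$ and $\sigma_kb_k=z$ at $p''$. So this multiplies $a_k$ and $b_k$ by
constants whose ratio is general. The sections $a_kb_l$ and $a_lb_k$ are
independent, since $A_k\not\sim A_l$. Hence $e_1+e_2$ is a general member
of the pencil
\[
|\cO_E(2)(-A_k-A_l-p'-p'')|.
\]
This pencil differs from $|\cO_E(1)(-A_k)|$, because
$\cO_E(A_l+p'+p'')\not\cong\cO_E(1)$. So $\tau_1\ne\tau_2$. Also, the
$e_i$ avoid $p'$, $p''$ and $A_l$, and by symmetry they avoid $A_k$.

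Since $x$ embeds $E$, general conics $q_k$ and $q_l$ through $x(A_k)$ and
$x(A_l)$ do not vanish at $x(e_i)$. A general plane $\Pi_j$ is disjoint
from the two lines $\overline{e_i\tau_i}$, so $u_j$ does not vanish at
our two points either.

(3) The bundle $\cO(1)$ has degree $2$ on $\rho$, so
$x\colon\rho\to\PP^2$ is not constant. Its image avoids $x(A_j)$.
Otherwise $u_k(\tau)$ and $u_l(\tau)$ would both vanish at a point of
$A_j$ for some $\tau$. That point would lie in
$\{p',p'',e_1,e_2\}\cup A_k\cup A_l$, which is false for general $A_j$.
The conics through $x(A_j)$ therefore cut a base point free system of
degree $4$ on $\rho$. A general member is reduced and avoids any given
finite set.

(4) Fix a general $\tau$. Then $E_\tau\subset\PP^3$ is a nondegenerate
quintic with one node. The $\Pi_j$ project to three general planes, and
$\Gamma_j$ projects to a general conic through three of the five points
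in which its plane meets $E_\tau$. These five points are in linearly
general position. Once the plane $u_j=0$ and its conic are fixed, the
other two planes cut general lines on it, and their conics cut general
pairs of points on those lines. All the assertions follow.
\end{proof}

\end{document}
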